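\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\per}{\mathrm{per}}
\newcommand{\Cov}{\mathrm{Cov}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{A single first-order transition in the high-dimensional Potts model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We study the nearest-neighbor ferromagnetic $q$-state Potts model on $\Z^d$.
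For $q\ge3$ and $d\ge3$, the model is conjectured to have exactly one phase transition, at which one disordered and $q$ ordered phases coexist.
We prove this for every $q\ge3$ and every $d\ge d_0$, where $d_0$ is an absolute constant.
We determine the periodic Gibbs measures at all temperatures and show that every pure periodic phase has exponential decay of correlations, including at the transition.
The proof extends Gaussian domination from the torus to all ergodic Gibbs measures, deduces product bounds for the spins along paths, and uses these bounds in a disagreement-percolation argument for two independent samples.
It follows that, for these $q$ and $d$, the free and wired random-cluster measures differ at the critical point and nowhere else.
\end{abstract}

\section{Introduction}

At a first-order phase transition, several phases coexist and the order parameter jumps, while the correlation length within each phase is expected to stay finite.
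There are two main rigorous approaches to such transitions.
Contour expansions describe the phase diagram completely, but they need each phase to be a small perturbation of a reference state.
Reflection positivity needs no such reference state, but it usually gives only a lower bound on the number of phases and of transitions.

The standard example is the ferromagnetic $q$-state Potts model on $\Z^d$.
For $q\ge3$ and $d\ge3$, it is expected to have $q+1$ pure phases at the critical inverse temperature $\beta_c$, and exactly $q$ at every $\beta>\beta_c$.
In the language of the random-cluster model, the latter statement is the conjecture that the free and wired measures agree throughout the supercritical regime; see~\cite[Section~5.3]{grimmett}.

The cases $q=2$ and $d=2$ are understood.
For the Ising model, the translation-invariant Gibbs measures are known at all temperatures through the work of Bodineau~\cite{bodineau}, Aizenman--Duminil-Copin--Sidoravicius~\cite{ads} and Raoufi~\cite{raoufi}, by arguments specific to $q=2$.
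In the plane, the phase diagram was determined in~\cite{bdc,cdiv,dst,dghmt} with the help of duality.
For general $q$ and $d$, correlations decay exponentially when $\beta<\beta_c$~\cite{drt}, and the expected description above $\beta_c$ holds outside a countable set of temperatures~\cite{pfister,grimmett}.
When $q$ is large in terms of $d$, Koteck\'y--Shlosman~\cite{ks} proved that there is a first-order transition, and contour methods yield the phase diagram~\cite{martirosian,lmmrs}.

For fixed $q\ge3$, the natural place to look for a proof is high dimension, where the model approaches its mean-field counterpart, as shown by Kesten--Schonmann~\cite{kesten}.
The closest earlier result is that of Biskup--Chayes~\cite{bc}.
Using the infrared bound, they proved that, for $d$ large in terms of $q$, the magnetization stays near its mean-field value and therefore jumps at some temperature.
Their estimates have an error that is small but positive for each $d$.
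Hence, they do not show that the magnetization vanishes all the way up to the jump, and they exclude neither further jumps nor additional phases.
First-order transitions have also been established for interactions of long range~\cite{bcc,gm}.
To our knowledge, the phase diagram of the nearest-neighbor three-state model has not been determined in any dimension $d\ge3$.

In this paper, we determine it for all $q\ge3$ in all sufficiently high dimensions, with a threshold that does not depend on $q$.

Our strategy comes from the work of He~\cite{he} on the Heilmann--Lieb liquid-crystal model, which builds on that of Hadas--Peled~\cite{hp} on hard squares.
There, a reflection-positivity proof of coexistence is upgraded to a classification of the periodic Gibbs measures in three steps.
The chessboard estimate is transferred from the torus to products of infinite-volume Gibbs measures.
Joint patterns of two independent samples along a line are then controlled by a transfer matrix.
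Finally, disagreement percolation~\cite{vdb} shows that two measures in the same phase are equal.

In~\cite{he,hp}, defects are rare, and this is what stops disagreements from spreading.
In the three-state Potts model near $\beta_c$, two independent samples of one ordered phase disagree at about half of the sites, so each step has to change.
First, we transfer Gaussian domination in place of the chessboard estimate (Proposition~\ref{prop:GD}).
The resulting bound is centered at the magnetization of the given ergodic measure, so it distinguishes coexisting phases without a Peierls argument.
Second, we deduce that, on sufficiently thin sets of any size, the law of the spins is bounded by a product measure up to a small loss per site (Theorem~\ref{thm:product}).
Third, we thin out the disagreement set with the two-replica bonds of Chayes--Machta--Redner~\cite{cmr}; see also Sheffield's cluster swapping~\cite{sheffield}.
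A transfer matrix then shows that open paths are subcritical.
An arbitrary path need not be thin, but it contains a thin subset whose size is proportional to its diameter.
We extract this subset by a dyadic scheme of the kind developed for level sets of the Gaussian free field~\cite{rs,grs}.

\paragraph{Model and main results}

We represent the $q$ colors by the standard basis vectors $e_1,\dots,e_q$ of $\R^q$, and set $\Omega:=\{e_1,\dots,e_q\}^{\Z^d}$.
The formal Hamiltonian is
\begin{equation}
H(\sigma):=-\sum_{xy}\sigma_x\cdot\sigma_y,
\end{equation}
where the sum runs over the nearest-neighbor edges of $\Z^d$.
At inverse temperature $\beta>0$, let $\mu^0$ be the infinite-volume Gibbs measure with free boundary conditions, and $\mu^i$, $1\le i\le q$, the one with constant boundary conditions $e_i$.
Define
\begin{equation}
\beta_c:=\inf\{\beta>0\mid\mu^1(\sigma_0=e_1)>1/q\}\in(0,\infty).
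\end{equation}
A measure is \textbf{periodic} if it is invariant under a finite-index subgroup of the translations.
Distances are measured in the sup-norm.

\begin{theorem}[Phase diagram]
\label{thm:main}
There exists $d_0$ such that the following hold for all $d\ge d_0$ and all integers $q\ge3$.
\begin{enumerate}
\item If $\beta=\beta_c$, then $\mu^0,\mu^1,\dots,\mu^q$ are distinct and extremal, and every periodic Gibbs measure is a convex combination of them.
\item If $\beta>\beta_c$, then $\mu^1,\dots,\mu^q$ are distinct and extremal, and every periodic Gibbs measure is a convex combination of them.
\item If $\beta\ge\beta_c$ and $1\le i\le q$, then $\mu^i(\sigma_0=e_i)\ge1/2$.
\item Let $\mu=\mu^0$ with $\beta\le\beta_c$, or $\mu\in\{\mu^1,\dots,\mu^q\}$ with $\beta\ge\beta_c$.
Let $f,g:\Omega\to[-1,1]$ be measurable and depend only on the spins in $A$ and $B$, respectively, where $A$ is finite.
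Then,
\begin{equation}
\label{eqn:decay}
|\Cov_\mu(f,g)|\le C_d\,|A|\,e^{-\dist(A,B)/4000},
\end{equation}
where $C_d$ depends only on $d$.
\end{enumerate}
\end{theorem}

It is classical that the Gibbs measure is unique for $\beta<\beta_c$, so all temperatures are accounted for.
Let $\phi^0$ and $\phi^1$ be the free and wired random-cluster measures on $\Z^d$ with cluster weight $q$ and edge parameter $1-e^{-\beta}$.

\begin{corollary}
\label{cor:FK}
Let $d\ge d_0$, and let $q\ge3$ be an integer.
Then, $\phi^0=\phi^1$ if and only if $\beta\ne\beta_c$.
Equivalently, $\beta_c$ is the unique point at which the pressure is not differentiable.
\end{corollary}

\paragraph{Organization of the paper}

Section~\ref{sec:preliminaries} collects standard facts, proves Gaussian domination for ergodic Gibbs measures, and gives a criterion for the absence of percolation in terms of thin sets.
Section~\ref{sec:mean field} contains the estimates that we need for the mean-field system.
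In Section~\ref{sec:characterizations}, we prove the product bound and show that every ergodic Gibbs measure is either disordered or ordered in a quantitative sense.
In Section~\ref{sec:uniqueness}, we prove uniqueness within each phase and deduce the main results.
Section~\ref{sec:condition} discusses the assumptions on $d$ and $q$.

\section{Preliminaries}
\label{sec:preliminaries}

\subsection{Basic definitions}

Throughout, $d\ge7$, $q\ge3$, and
\begin{equation}
b:=2d\beta,\qquad L:=\log q.
\end{equation}
Let $\Lambda_r(x):=\{y\in\Z^d\mid\|y-x\|_\infty\le r\}$.
For functions $u,v$ on $\Z^d$ with values in $\R$ or $\R^q$, write $\ip{u}{v}:=\sum_xu_x\cdot v_x$ and $\|u\|^2:=\ip{u}{u}$.
The Euclidean norm on $\R^q$ is $|\cdot|$, and $\sigma_x^i$ is the $i$-th coordinate of $\sigma_x$.

Let $P$ be the transition operator of simple random walk, acting on each coordinate, and set
\begin{equation}
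G:=\sum_{n\ge0}P^n,\qquad Q:=G-I=P+P^2G.
\end{equation}
These operators are symmetric and have non-negative entries.
The Fourier symbol of $P$ is $\lambda(\xi):=\frac1d\sum_{j=1}^d\cos\xi_j$.
Integrals of functions of $\xi$ are taken with respect to the uniform probability measure on $[-\pi,\pi]^d$.

\subsection{Gibbs measures and the random-cluster representation}
\label{sec:standard}

The words \textbf{invariant} and \textbf{ergodic} refer to the full translation group $\Z^d$.
The \textbf{magnetization} of an invariant measure $\mu$ is the probability vector $m:=\mu(\sigma_0)\in\R^q$.
We use the following facts from~\cite[Chapters~7, 14 and~15]{georgii}.
A Gibbs measure is extremal if and only if it is tail-trivial, and every Gibbs measure has a unique decomposition into extremal ones.
Every invariant Gibbs measure is a mixture of ergodic Gibbs measures.
Among all invariant measures, the Gibbs measures maximize
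\begin{equation}
\label{eqn:variational}
h(\mu)+\frac b2\,\mu\big(\sigma_0\cdot(P\sigma)_0\big),
\end{equation}
where $h$ is the entropy per site.

Given $\sigma$, the \textbf{Edwards--Sokal bonds} are obtained by opening each edge $xy$ independently with probability $1-e^{-\beta\sigma_x\cdot\sigma_y}$.
For finite $S\subset\Z^d$, let $\mu_S^0$ and $\phi_S^0$ be the free Potts and random-cluster measures on the graph induced by $S$.
We add $\beta$ as a subscript when needed.
The following facts are standard; see~\cite[Chapters~1 and~3--5]{grimmett} and~\cite[Section~6]{ghm}.
\begin{enumerate}
\item[(R1)] On a finite graph, the Edwards--Sokal bonds of the Potts measure have the random-cluster law, and, given the bonds, the clusters are colored independently and uniformly.
In particular, $\phi_S^0(x\not\leftrightarrow y)=\frac{q}{q-1}\mu_S^0(\sigma_x\ne\sigma_y)$.
\item[(R2)] The measure $\phi^0_S$ is stochastically increasing in $\beta$.
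In a larger finite graph, the conditional law of the bonds inside $S$ given all other bonds dominates $\phi_S^0$.
\item[(R3)] As $S\uparrow\Z^d$ along any sequence, $\mu_S^0\to\mu^0$ and $\phi^0_S\to\phi^0$.
The measure $\mu^0$ is invariant, and $\mu^1,\dots,\mu^q$ are ergodic.
The Edwards--Sokal bonds have law $\phi^0$ under $\mu^0$ and law $\phi^1$ under each of $\mu^1,\dots,\mu^q$.
Moreover, $\mu^i(\sigma_0=e_i)=\frac1q+\frac{q-1}q\phi^1(0\leftrightarrow\infty)$.
\item[(R4)] For $\beta<\beta_c$, the Gibbs measure is unique.
For $\beta>\beta_c$, both $\phi^0$ and $\phi^1$ have an infinite cluster.
\item[(R5)] As functions of $\beta$, the $\phi^0$-probability of an increasing local event is left-continuous, and $\phi^1(0\leftrightarrow\infty)$ is right-continuous.
The pressure is differentiable at $\beta$ if and only if $\phi^0=\phi^1$.
\end{enumerate}
We also record a standard consequence of monotonicity.
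If $f:\Omega\to[-1,1]$ depends only on the spins in $A\subset S$, then
\begin{equation}
\label{eqn:free comparison}
|\mu_S^0(f)-\mu^0(f)|\le2\phi^0(A\leftrightarrow S^c).
\end{equation}
Indeed, for finite $S'\supset S$, couple $\omega\sim\phi_S^0$ and $\omega'\sim\phi^0_{S'}$ monotonically, edge by edge, while exploring the $\omega'$-clusters of $S'\setminus S$.
When the exploration ends, the unexplored set has a closed edge boundary in both configurations, so the two spin configurations can be taken equal on it.
Letting $S'\uparrow\Z^d$ gives~\eqref{eqn:free comparison}.

\subsection{Reflection positivity and Gaussian domination}

Let $\mu_N^\per$ be the Potts measure on the torus $\Z^d/N\Z^d$.
Since $\sigma_x\cdot\sigma_y=1-\frac12|\sigma_x-\sigma_y|^2$, the Gaussian domination bound of Fr\"ohlich--Simon--Spencer applies to it.
In our normalization, the bound reads as follows.

\begin{lemma}[Gaussian domination, \cite{fss}; see also {\cite[Section~5]{biskup}}]
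\label{lem:FSS}
For even $N\ge4$ and all $\psi:\Z^d/N\Z^d\to\R^q$,
\begin{equation}
\mu_N^\per\big(e^{\ip{(I-P)\psi}{\sigma}}\big)\le\exp\Big\{\frac1{2b}\ip{\psi}{(I-P)\psi}\Big\}.
\end{equation}
\end{lemma}

A given Gibbs measure is not known in advance to arise from the torus.
To reach it, we isolate the argument behind the infinite-volume chessboard estimates of~\cite[Proposition~3.8]{hp} and~\cite[Section~2.3]{he}.
For a local function $F$, let $F_z$ denote its translate by $z$.

\begin{lemma}
\label{lem:transfer}
Let $F\ge0$ be a local function, $K\ge0$, and $M\in\Z_{>0}$.
Suppose that, for all large $N\in2M\Z$ and all $Y\subset M\Z^d/N\Z^d$,
\begin{equation}
\mu_N^\per\Big(\prod_{z\in Y}F_z\Big)\le K^{|Y|}.
\end{equation}
Then, $\mu(F)\le K$ for every invariant Gibbs measure $\mu$.
\end{lemma}

\begin{proof}
Let $Y_N$ consist of those $z\in M\Z^d$ for which the support of $F$, translated by $z$, lies in $[0,N)^d$.
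By the DLR equations, the law of the spins in this box under $\mu$ has density at most $e^{3\beta dN^{d-1}}$ with respect to $\mu^\per_N$.
Let $t>0$.
Using Jensen's inequality, changing the measure, and expanding the product, we get
\begin{equation}
|Y_N|\,\mu\big(\log(1+tF)\big)
\le\log\mu\Big(\prod_{z\in Y_N}(1+tF_z)\Big)
\le3\beta dN^{d-1}+|Y_N|\log(1+tK).
\end{equation}
Since $|Y_N|\sim(N/M)^d$, it follows that $\mu(\log(1+tF))\le\log(1+tK)$.
Divide by $t$ and let $t\downarrow0$.
\end{proof}

\begin{proposition}[Gaussian domination in a pure phase]
\label{prop:GD}
Let $\mu$ be an ergodic Gibbs measure with magnetization $m$.
For every finitely supported $v:\Z^d\to\R^q$,
\begin{equation}
\label{eqn:GD}
\mu\big(e^{\ip{v}{\sigma-m}}\big)\le\exp\Big\{\frac1{2b}\ip{v}{Gv}\Big\}.
\end{equation}
\end{proposition}

\begin{proof}
Let $\psi$ be finitely supported.
The quadratic form of $I-P$ is additive over functions whose supports are at distance at least two from one another.
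Applying Lemma~\ref{lem:FSS} to sums of well-separated translates of $\psi$, and then Lemma~\ref{lem:transfer}, we obtain
\begin{equation}
\label{eqn:GD local}
\mu\big(e^{\ip{(I-P)\psi}{\sigma}}\big)\le\exp\Big\{\frac1{2b}\ip{\psi}{(I-P)\psi}\Big\}.
\end{equation}
Let $\tilde P:=(I+P)/2$, whose symbol $\tilde\lambda$ takes values in $[0,1]$ and equals $1$ only at $\xi=0$.
Take $\psi:=\frac12\sum_{k=0}^{n-1}\tilde P^kv$.
Then, $(I-P)\psi=v-\tilde P^nv$, and
\begin{equation}
\ip{\psi}{(I-P)\psi}=\int|\hat v|^2\,\frac{(1-\tilde\lambda^n)^2}{1-\lambda}\le\ip{v}{Gv}.
\end{equation}
The exponent on the left of~\eqref{eqn:GD local} equals $\ip{v}{\sigma-\tilde P^n\sigma}$.
By ergodicity, the spectral measure of $\sigma-m$ has no atom at $0$, so $(\tilde P^n\sigma)_x\to m$ in $L^2(\mu)$ for each $x$.
Bounded convergence gives~\eqref{eqn:GD}.
\end{proof}

\subsection{Thin sets}
\label{sec:thin}

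Let $\delta\in(0,10^{-3}]$ be an absolute constant, whose value is fixed in Lemma~\ref{lem:stability}.
The threshold $d_0$ is chosen in this subsection and depends only on $\delta$.
A finite set $A\subset\Z^d$ is \textbf{thin} if
\begin{equation}
\ip{u}{Qu}\le\delta^2\|u\|^2\quad\text{for all }u:\Z^d\to\R\text{ supported in }A.
\end{equation}

We now construct large thin subsets of paths.
Introduce the length scales
\begin{equation}
\ell:=d^2,\qquad g_k:=\lceil(3/2)^k\ell\rceil,\qquad R_0:=\ell,\qquad R_k:=2R_{k-1}+g_k\quad(k\ge1).
\end{equation}
Since $2^{-k}R_k=\ell+\sum_{j=1}^k2^{-j}g_j\le4\ell+1$, we have $R_k\le5\ell\,2^k$.
A \textbf{$0$-skeleton} rooted at $x$ is a self-avoiding path with $\ell$ vertices that starts at $x$.
For $k\ge1$, a \textbf{$k$-skeleton} rooted at $x$ consists of two $(k-1)$-skeletons, both contained in $\Lambda_{R_k}(x)$, one rooted at $x$ and the other at a vertex at distance exactly $R_k$ from $x$.
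These two halves are at distance at least $R_k-2R_{k-1}=g_k$ from each other.
Thus, a $k$-skeleton consists of $2^k$ disjoint paths with $\ell$ vertices each, which we call its \textbf{strands}.

\begin{lemma}
\label{lem:skeletons}
Every self-avoiding path from $x$ to a vertex at distance at least $R_k$ from $x$ contains a $k$-skeleton rooted at $x$.
The number $N_k$ of $k$-skeletons rooted at $x$ satisfies
\begin{equation}
\label{eqn:skeleton count}
N_k\le\big[(2d)^{\ell-1}(44\ell)^d\big]^{2^k}.
\end{equation}
\end{lemma}

\begin{proof}
For $k=0$, take the first $\ell$ vertices.
For $k\ge1$, stop the path at its first vertex at distance $R_k$ from $x$.
The stopped path lies in $\Lambda_{R_k}(x)$, and we apply the induction hypothesis to it and to its reversal.

For the count, $N_0\le(2d)^{\ell-1}$ and $N_k\le(2R_k+1)^dN_{k-1}^2\le(11\ell\,2^k)^dN_{k-1}^2$.
The bound follows because $\prod_{j\ge1}(11\ell\,2^j)^{2^{-j}}=44\ell$.
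\end{proof}

\begin{lemma}
\label{lem:thin}
If $d$ is large enough in terms of $\delta$, then every set of at most $\ell$ vertices is thin, and so is the vertex set of every skeleton.
\end{lemma}

\begin{proof}
Let $J$ be the value of $\int(1-\lambda)^{-3}$ in dimension seven, which is finite.
In dimension $d\ge7$, $\lambda$ is the average of the seven-dimensional symbols over all choices of seven coordinates.
By convexity, $\int(1-\lambda)^{-3}\le J$.

Suppose that $u$ is supported on at most $\ell$ vertices, so that $|\hat u|^2\le\ell\|u\|^2$.
By Hoeffding's inequality, the set $\{\lambda>d^{-1/4}\}$ has measure at most $e^{-\sqrt d/2}$.
Using H\"older's inequality on this set, we find for $d\ge16$ that
\begin{equation}
\label{eqn:small sets}
\ip{u}{Qu}=\int|\hat u|^2\frac{\lambda}{1-\lambda}\le\Big(2d^{-1/4}+\ell J^{1/3}e^{-\sqrt d/3}\Big)\|u\|^2.
\end{equation}
The prefactor tends to zero as $d\to\infty$, which proves the first claim.

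Next, let $\|x-y\|_\infty=r\ge1$.
Then, $Q(x,y)=(P^rG)(x,y)$.
Since $t^r(1-t)^2\le r^{-2}$ for $t\in[0,1]$, and since $\lambda$ and $-\lambda$ have the same distribution,
\begin{equation}
Q(x,y)\le\int\frac{|\lambda|^r}{1-|\lambda|}\le\frac1{r^2}\int(1-|\lambda|)^{-3}\le\frac{2J}{r^2}.
\end{equation}
Let $x$ be a vertex of a $k$-skeleton.
The strands not containing $x$ split into $k$ groups, of which the $j$-th consists of $2^{j-1}$ strands at distance at least $g_j$ from $x$.
The sum of $Q(x,y)$ over the vertices $y$ of these strands is therefore at most
\begin{equation}
\sum_{j\ge1}2^{j-1}\ell\cdot\frac{2J}{g_j^2}\le\frac J\ell\sum_{j\ge1}(8/9)^j=\frac{8J}{\ell}.
\end{equation}
Hence, if $u$ is supported on the skeleton, pairs of vertices in distinct strands contribute at most $8J\ell^{-1}\|u\|^2$ to $\ip{u}{Qu}$.
Pairs in a common strand are controlled by~\eqref{eqn:small sets}, and the second claim follows.
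\end{proof}

Fix $d_0$ so that, for all $d\ge d_0$, Lemma~\ref{lem:thin} applies and
\begin{equation}
\label{eqn:d0}
2\,(0.99)^{\ell-1}(44\ell)^d\le e^{-\ell/100}.
\end{equation}
This is possible because $\ell=d^2$ and $0.99<e^{-1/100}$.
From now on, $d\ge d_0$.

\begin{proposition}[Percolation criterion]
\label{prop:criterion}
Let $(X_x)_{x\in\Z^d}$ be a random field with values in a finite set $\mathcal X$.
Let $\rho:\mathcal X\to[0,\infty)$, and let $W:\mathcal X^2\to[0,\infty)$ be symmetric.
Suppose that:
\begin{enumerate}
\item $\P(X_A=s)\le\prod_{x\in A}\rho(s_x)$ for every thin set $A$ and every $s\in\mathcal X^A$;
\item given $X$, the edges are open independently, and $xy$ is open with probability at most $W(X_x,X_y)/(2d)$;
\item the weight of a strand satisfies
\begin{equation}
\label{eqn:strand weight}
\sum_{s_1,\dots,s_\ell\in\mathcal X}\ \prod_{n=1}^\ell\rho(s_n)\prod_{n=1}^{\ell-1}W(s_n,s_{n+1})\le2\,(0.99)^{\ell-1}.
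\end{equation}
\end{enumerate}
Then, for all $x\in\Z^d$ and $r\ge5\ell$,
\begin{equation}
\label{eqn:one arm}
\P(x\text{ is joined by an open path to a vertex at distance at least }r)\le e^{-r/1000}.
\end{equation}
\end{proposition}

\begin{proof}
Choose $k\ge0$ with $5\ell\,2^k\le r<10\ell\,2^k$.
By Lemma~\ref{lem:skeletons}, the event in~\eqref{eqn:one arm} implies that all strands of some $k$-skeleton rooted at $x$ are open.
Fix such a skeleton and sum over the values of $X$ on its vertex set, which is thin.
The bound supplied by the three assumptions factorizes over the strands, so all of them are open with probability at most
\begin{equation}
\big[2\,(0.99)^{\ell-1}(2d)^{-(\ell-1)}\big]^{2^k}.
\end{equation}
By~\eqref{eqn:skeleton count} and~\eqref{eqn:d0}, the sum over all skeletons is at most $e^{-\ell2^k/100}\le e^{-r/1000}$.
\end{proof}

\section{The mean-field system}
\label{sec:mean field}

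Nothing in this section depends on $d$.
For a probability vector $m\in\R^q$, define
\begin{equation}
\mathrm{Ent}(m):=-\sum_im_i\log m_i,\qquad
\Phi_b(m):=\mathrm{Ent}(m)+\frac b2|m|^2,\qquad
p_i(m):=\frac{e^{bm_i}}{\sum_je^{bm_j}}.
\end{equation}

\subsection{The maximizers of $\Phi_b$}

\begin{lemma}[{\cite[Theorem~2.1]{ew}}]
\label{lem:EW}
Let $b_q:=\frac{2(q-1)}{q-2}\log(q-1)$.
Every maximizer $m$ of $\Phi_b$ satisfies $p(m)=m$.
The uniform vector is a maximizer if and only if $b\le b_q$.
Other maximizers exist if and only if $b\ge b_q$, and they are the $q$ permutations of a vector $(a_*,c_*,\dots,c_*)$.
The difference $a_*(b)-c_*(b)$ is continuous and increasing on $[b_q,\infty)$ and equals $\frac{q-2}{q-1}$ at $b_q$.
\end{lemma}

The two quantities in the next lemma will bound the growth rates of open paths in the disordered and ordered phases, respectively.

\begin{lemma}
\label{lem:rates}
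We have $b_q>2$ and $b_q/q<0.93$.
For all $b\ge b_q$, we have $a_*\ge(q+1)c_*$, $a_*\ge2/3$, and
\begin{equation}
\label{eqn:ordered rate}
bc_*\Big(qa_*+\frac45(q-2)c_*\Big)\le\frac{64}{45}\log2<0.986.
\end{equation}
\end{lemma}

\begin{proof}
The inequality $\log u>1-1/u$ at $u=q-1$ gives $b_q>2$.
The function
\begin{equation}
\chi(u):=\frac{2u\log u}{u^2-1}=\frac{\log u}{\sinh(\log u)}
\end{equation}
decreases on $(1,\infty)$, so $b_q/q=\chi(q-1)\le\chi(2)=\frac43\log2<0.93$.

Let $z:=a_*/c_*$.
By Lemma~\ref{lem:EW}, $z=e^{b(a_*-c_*)}\ge(q-1)^2\ge q+1$.
Consequently, $a_*=z/(z+q-1)\ge(q-1)/q\ge2/3$.
Since $bc_*=\log z/(z-1)$, the left-hand side of~\eqref{eqn:ordered rate} equals
\begin{equation}
\frac{\log z}{z-1}\cdot\frac{qz+\frac45(q-2)}{z+q-1}.
\end{equation}
For fixed $z>1$, this expression increases with $q$.
Put $u:=\sqrt z\ge2$, so that $q\le u+1$.
Replacing $q$ by $u+1$ gives the upper bound
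\begin{equation}
\chi(u)\Big(1+\frac45\cdot\frac{u-1}{u^2(u+1)}\Big).
\end{equation}
Both factors decrease on $[2,\infty)$, and their product at $u=2$ is $\frac43\log2\cdot\frac{16}{15}$.
\end{proof}

\subsection{Ordered and disordered vectors}

Set $q_0:=\lceil\exp(10^6)\rceil$ and
\begin{equation}
\Gamma:=e^{\delta(b+L)}.
\end{equation}
The factor $\Gamma$ will be the loss per site in the product bound.
With $b^+:=\max\{b,b_q\}$, define
\begin{equation}
(a,c):=\begin{cases}
1.001\,\big(a_*(b^+),c_*(b^+)\big)&\text{if }q<q_0\text{ and }b\le100L,\\
\big(\Gamma,\Gamma e^{-4b/5}\big)&\text{otherwise.}
\end{cases}
\end{equation}
A probability vector $m$ is \textbf{disordered} if
\begin{equation}
\label{eqn:disordered}
b\,\Gamma^2\max_ip_i(m)\le0.99.
\end{equation}
It is \textbf{$i$-ordered} if
\begin{equation}
\label{eqn:ordered 1}
m_i>1/2,\qquad\Gamma p_i(m)\le a,\qquad\Gamma p_j(m)\le c\quad\text{for all }j\ne i,
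\end{equation}
and, in addition, the parameters satisfy
\begin{equation}
\label{eqn:ordered 2}
b\ge2,\qquad a\ge(q+1)c,\qquad bc\Big(qa+\frac45(q-2)c\Big)\le0.99.
\end{equation}

\begin{lemma}
\label{lem:stability}
There exists an absolute constant $\delta\in(0,1/q_0]$ such that the following holds.
If $q<q_0$, $b\le100L$, and $\Phi_b(m)\ge\max\Phi_b-q\delta$, then $m$ is disordered or $i$-ordered for some $i$.
\end{lemma}

\begin{proof}
Otherwise, there are counterexamples $(\delta_n,q_n,b_n,m^{(n)})$ with $\delta_n\to0$.
Passing to a subsequence, we may assume that $q_n=q$, $b_n\to b$, and $m^{(n)}\to m$.
Then, $m$ maximizes $\Phi_b$, the corresponding vectors $p^{(n)}$ converge to $m$, and $\Gamma_n\to1$.

If $m$ is uniform, then $b\le b_q$, and the left-hand side of~\eqref{eqn:disordered} tends to $b/q<0.93$.
Thus, $m^{(n)}$ is eventually disordered.

If not, then $b\ge b_q$, one entry $m_i$ equals $a_*(b)$, and the others equal $c_*(b)>0$.
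By the continuity of $a_*$ and $c_*$, \eqref{eqn:ordered 1} holds for large $n$.
So does~\eqref{eqn:ordered 2}, by Lemma~\ref{lem:rates} applied at $b_n^+\ge b_n$ and the inequality $1.001^2\cdot0.986<0.99$.
Both cases give a contradiction.
\end{proof}

We fix this value of $\delta$.
For the remaining parameters, a crude condition suffices.

\begin{lemma}
\label{lem:crude}
Suppose that $q\ge q_0$ or $b>100L$.
If $m_i\ge0.9$ and $b\ge\max\{3L/2,100\}$, then $m$ is $i$-ordered.
\end{lemma}

\begin{proof}
For $j\ne i$, $p_j(m)\le e^{b(m_j-m_i)}\le e^{-4b/5}$, which gives~\eqref{eqn:ordered 1}.
Since $L\le2b/3$, we have $a/c\ge qe^{2b/15}\ge q+1$.
Finally,
\begin{equation}
bc\Big(qa+\frac45(q-2)c\Big)\le2bqac=2b\,e^{L+2\delta(b+L)-4b/5}\le2b\,e^{-b/10}<0.99,
\end{equation}
as required.
\end{proof}

\section{Characterizations of the ergodic Gibbs measures}
\label{sec:characterizations}

In this section, $\mu$ is an ergodic Gibbs measure, $m$ is its magnetization, and $p:=p(m)$.

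\subsection{The Biskup--Chayes approach}

We begin with a version of the mean-field bound of~\cite{bc}, in which we keep the colors separate.
Let $E_i:=\mu\big(\sigma_0^i\,(P\sigma^i)_0\big)$ be the probability that the origin and a uniformly chosen neighbor both have color $i$.

\begin{lemma}
\label{lem:BC}
We have
\begin{equation}
\label{eqn:BC}
\max\{L,b/2\}\le\max\Phi_b\le\mathrm{Ent}(m)+\frac b2\sum_iE_i,
\qquad
\frac b2E_i\le\frac b2m_i^2+\delta\quad\text{for all }i.
\end{equation}
In particular, $\Phi_b(m)\ge\max\Phi_b-q\delta$.
\end{lemma}

\begin{proof}
For the first inequality, evaluate $\Phi_b$ at the uniform vector and at $e_1$.
For the second, compare $\mu$ with product measures in~\eqref{eqn:variational} and use $h(\mu)\le\mathrm{Ent}(m)$.

Expanding~\eqref{eqn:GD} to second order gives $\Var_\mu\ip{v}{\sigma}\le\ip{v}{Gv}/b$.
Since $\{0\}$ is thin, $(P^2G)(0,0)=Q(0,0)\le\delta^2$.
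Hence, $\Var_\mu(\sigma_0^i)\le(1+\delta^2)/b$ and $\Var_\mu((P\sigma^i)_0)\le\delta^2/b$.
By the Cauchy--Schwarz inequality, $E_i-m_i^2\le2\delta/b$.
\end{proof}

\subsection{A product bound on thin sets}

Lemma~\ref{lem:BC} concerns one or two spins at a time.
The following estimate controls arbitrarily many.

\begin{theorem}
\label{thm:product}
For every thin set $A$ and every choice of colors $(i_x)_{x\in A}$,
\begin{equation}
\mu\big(\sigma_x=e_{i_x}\text{ for all }x\in A\big)\le\prod_{x\in A}\Gamma p_{i_x}.
\end{equation}
\end{theorem}

\begin{proof}
Let $n:=|A|$.
For a spin configuration $s=(e_{i_x})_{x\in A}$, write $\mu[s]:=\mu(\sigma_A=s)$ and $p[s]:=\prod_{x\in A}p_{i_x}$.
Let $s'$ be another such configuration, and extend $u:=s-s'$ by zero outside $A$.
Replacing $\sigma$ by $\sigma+u$ adds $b\ip{Pu}{\sigma}+\frac b2\ip{u}{Pu}$ to $-\beta H$.
Moreover, $e^{b\ip{Pu}{m}}=e^{b\ip{u}{m}}=p[s]/p[s']$.
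The DLR equations therefore give
\begin{equation}
\mu[s]=\frac{p[s]}{p[s']}\,e^{\frac b2\ip{u}{Pu}}\,\mu\Big(\one_{\sigma_A=s'}\,e^{b\ip{Pu}{\sigma-m}}\Big).
\end{equation}
We apply H\"older's inequality with exponents $1/(1-\delta)$ and $1/\delta$, and then Proposition~\ref{prop:GD} with $v=(b/\delta)Pu$:
\begin{equation}
\label{eqn:holder}
\mu[s]\,p[s']\le p[s]\,\mu[s']^{1-\delta}\exp\Big\{\frac b2\ip{u}{Pu}+\frac b{2\delta}\ip{u}{P^2Gu}\Big\}.
\end{equation}
Let $\bar u_x:=|u_x|$, so that $\|\bar u\|^2\le2n$.
The operators $P$ and $P^2G$ have non-negative entries and sum to $Q$.
As $A$ is thin, the exponent in~\eqref{eqn:holder} is at most $\frac b{2\delta}\ip{\bar u}{Q\bar u}\le\delta bn$.

It remains to sum~\eqref{eqn:holder} over the $q^n$ choices of $s'$.
We have $\sum_{s'}p[s']=1$ and, by concavity, $\sum_{s'}\mu[s']^{1-\delta}\le q^{\delta n}$.
Thus, $\mu[s]\le p[s]\,e^{\delta(b+L)n}$.
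\end{proof}

\subsection{The dichotomy between order and disorder}

\begin{proposition}
\label{prop:dichotomy}
For all $q\ge3$ and $\beta>0$, the magnetization of every ergodic Gibbs measure is disordered or $i$-ordered for some $i$.
\end{proposition}

\begin{proof}
We distinguish three ranges of parameters.
In the first two, we also check that
\begin{equation}
\label{eqn:seed}
|m|^2\ge0.96\quad\text{when }b=100L,
\end{equation}
which is the input for the third.

\emph{Case 1: $q<q_0$ and $b\le100L$.}
The claim follows from Lemmas~\ref{lem:BC} and~\ref{lem:stability}.
Since $q\delta\le1\le L$, Lemma~\ref{lem:BC} also gives $L+\frac b2|m|^2\ge\frac b2-L$, which implies~\eqref{eqn:seed}.

\emph{Case 2: $q\ge q_0$ and $b\le100L$.}
Here, $\Gamma^2\le q^{202\delta}\le q^{1/4}$.
Call a color $i$ \emph{heavy} if $m_i\ge1/200$, and \emph{light} otherwise.
Let $w$ be the total mass of the heavy colors under $m$, and $t:=\max_im_i$.
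There are at most $200$ heavy colors, so the chain rule for entropy gives
\begin{equation}
\mathrm{Ent}(m)\le\log201+(1-w)L.
\end{equation}
Every light color satisfies $p_i\le e^{b/200}/q\le q^{-1/2}$.
By Theorem~\ref{thm:product}, applied to the endpoints of an edge,
\begin{equation}
\sum_{i\text{ light}}E_i\le\Gamma^2\sum_{i\text{ light}}p_i^2\le q^{-1/4}.
\end{equation}
For the heavy colors, we use the last inequality in~\eqref{eqn:BC}.
With $U:=\max\{L,b/2\}$, we arrive at
\begin{equation}
\label{eqn:large q}
U\le(1-w)L+\frac b2tw+\log201+200\delta+50Lq^{-1/4}\le(1-w)L+\frac b2tw+80,
\end{equation}
where we used $Lq^{-1/4}\le4/e$.

If no color is heavy, then $b\Gamma^2\max_ip_i\le100Lq^{-1/4}\le0.99$, so $m$ is disordered.
By~\eqref{eqn:large q} with $w=0$, this cannot happen when $b=100L$.

Otherwise, $w\ge1/200$, and~\eqref{eqn:large q} gives $U-bt/2\le80/w\le16000$.
Since $U\ge L\ge10^6$, it follows that $bt/2\ge0.98\,U$.
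Hence, $t\ge0.98$ and $b\ge1.96L$.
Lemma~\ref{lem:crude} shows that $m$ is $i$-ordered for some $i$, and $|m|^2\ge t^2\ge0.96$.

\emph{Case 3: $b>100L$.}
Let $\beta_1:=100L/(2d)<\beta$.
Fix $y\in\Z^d$ and a box $S$ containing $0$ and $y$.
On the torus, $\sigma_z\ne\sigma_{y+z}$ implies that $z$ and $y+z$ are not connected inside $S+z$ by Edwards--Sokal bonds.
By (R2), this disconnection has conditional probability at most $K:=\phi^0_{S,\beta_1}(0\not\leftrightarrow y)$ given the bonds not inside $S+z$.
Thus, Lemma~\ref{lem:transfer} applies to $F=\one_{\sigma_0\ne\sigma_y}$ with this $K$, once $M$ is so large that the translates of $S$ by $M\Z^d$ are disjoint.
Using (R1) and letting $S\uparrow\Z^d$, we get
\begin{equation}
\mu(\sigma_0\ne\sigma_y)\le\frac32\,\mu^0_{\beta_1}(\sigma_0\ne\sigma_y).
\end{equation}
Average over $y\in\Lambda_n(0)$ and let $n\to\infty$.
By the ergodic theorem, the left-hand side tends to $1-|m|^2$.
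By~\eqref{eqn:seed}, applied to the ergodic components of $\mu^0_{\beta_1}$, the limit on the right is at most $0.06$.
Therefore, $\max_im_i\ge|m|^2\ge0.94$, and Lemma~\ref{lem:crude} applies.
\end{proof}

\section{Uniqueness within each phase}
\label{sec:uniqueness}

\subsection{Disagreement percolation}

The goal of this subsection is to treat the ordered phases.

\begin{proposition}
\label{prop:ordered}
For each $1\le i\le q$, at most one ergodic Gibbs measure has $i$-ordered magnetization.
If it exists, it satisfies~\eqref{eqn:decay}.
\end{proposition}

Let $\sigma$ and $\sigma'$ be independent, with Gibbs laws $\mu$ and $\mu'$, and set $\tau:=\sigma-\sigma'$.
Given $(\sigma,\sigma')$, open each edge $xy$ independently with probability
\begin{equation}
1-e^{-\beta(\tau_x\cdot\tau_y)_+},\qquad\text{where }t_+:=\max\{t,0\}.
\end{equation}
We call the open edges \textbf{disagreement bonds}, since $\sigma$ and $\sigma'$ differ at both of their endpoints.
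Write $\P$ for the joint law of the spins and bonds.
The next lemma is the argument of van den Berg~\cite{vdb}, in the form used in~\cite{hp,he}, applied to bonds of the type introduced in~\cite{cmr}.

\begin{lemma}
\label{lem:disagreement}
Suppose that all clusters of disagreement bonds are finite almost surely.
Then, $\mu=\mu'$.
Moreover, for $f,g,A,B$ as in Theorem~\ref{thm:main},
\begin{equation}
|\Cov_\mu(f,g)|\le2\P(A\leftrightarrow B).
\end{equation}
\end{lemma}

\begin{proof}
Let $\mathcal C$ be the union of the clusters that meet $A$, and fix a finite set $S\supset A$.
The event $\{\mathcal C=S\}$ depends only on the edges meeting $S$, and it forces all edges leaving $S$ to be closed.
Condition on $\sigma$ and $\sigma'$ outside $S$.
By the DLR equations, the joint weight of the spins in $S$ and the edges meeting $S$ is a product over these edges.
The factor of $xy$ is
\begin{equation}
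e^{\frac\beta2(\sigma_x+\sigma'_x)\cdot(\sigma_y+\sigma'_y)}\times
\begin{cases}
e^{-\frac\beta2|\tau_x\cdot\tau_y|}&\text{if }xy\text{ is closed},\\
e^{\frac\beta2\tau_x\cdot\tau_y}-e^{-\frac\beta2|\tau_x\cdot\tau_y|}&\text{if }xy\text{ is open}.
\end{cases}
\end{equation}
Exchanging $\sigma$ and $\sigma'$ on $S$ preserves $\sigma+\sigma'$.
It preserves $\tau_x\cdot\tau_y$ for edges inside $S$, and changes its sign for edges leaving $S$.
Hence, it preserves every factor on $\{\mathcal C=S\}$.
Summing over $S$, we find that exchanging $\sigma$ and $\sigma'$ on $\mathcal C$ preserves $\P$.
In particular, $\mu(f)=\mu'(f)$, so $\mu=\mu'$.

Now,
\begin{equation}
2\,\Cov_\mu(f,g)=\E\big[(f(\sigma)-f(\sigma'))(g(\sigma)-g(\sigma'))\big].
\end{equation}
On $\{\mathcal C\cap B=\emptyset\}$, the exchange reverses the sign of the integrand, so this event contributes zero.
Elsewhere, the integrand is at most $4$ in absolute value.
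\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:ordered}]
By symmetry, it suffices to consider the color $1$.
Let $\mu,\mu'$ be ergodic Gibbs measures, possibly equal, whose magnetizations are $1$-ordered.
We apply Proposition~\ref{prop:criterion} to their disagreement bonds, where $X_x\in\{1,\dots,q\}^2$ is the pair of colors at $x$.

Let $(\alpha_1,\dots,\alpha_q):=(a,c,\dots,c)$.
By Theorem~\ref{thm:product}, \eqref{eqn:ordered 1}, and independence, the first assumption holds with $\rho(i,j):=\alpha_i\alpha_j$.
If $i\ne j$ and $k\ne l$, then
\begin{equation}
\big((e_i-e_j)\cdot(e_k-e_l)\big)_+=\one_{i=k}+\one_{j=l}.
\end{equation}
Thus, the second assumption holds with
\begin{equation}
W\big((i,j),(k,l)\big):=b\,(\one_{i=k}+\one_{j=l})\,\one_{i\ne j}\one_{k\ne l}.
\end{equation}

Only pairs of distinct colors contribute to~\eqref{eqn:strand weight}.
On such pairs, define the transfer matrix $T(s,s'):=W(s,s')\rho(s')$ and the test vector
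\begin{equation}
\zeta(i,j):=\begin{cases}1&\text{if }1\in\{i,j\},\\4/5&\text{otherwise.}\end{cases}
\end{equation}
Then, $(T\zeta)(i,j)=b(D_i+D_j)$, where $D_i:=\alpha_i\sum_{l\ne i}\alpha_l\zeta(i,l)$.
Explicitly,
\begin{equation}
D_1=(q-1)ac,\qquad D_j=ac+\frac45(q-2)c^2\quad(j\ne1).
\end{equation}
Consequently,
\begin{equation}
\frac{(T\zeta)(i,j)}{\zeta(i,j)}=
\begin{cases}
bc\big(qa+\frac45(q-2)c\big)&\text{if }1\in\{i,j\},\\[2pt]
bc\big(\frac52a+2(q-2)c\big)&\text{otherwise.}
\end{cases}
\end{equation}
The second expression is at most the first, because $a\ge4c$ and $4(q-\frac52)\ge\frac65(q-2)$ for $q\ge3$.
By~\eqref{eqn:ordered 2}, $T\zeta\le0.99\,\zeta$.
The same conditions give
\begin{equation}
\sum_{i\ne j}\rho(i,j)=2(q-1)ac+(q-1)(q-2)c^2\le3qac\le\frac3b\le\frac32.
\end{equation}
Since $4/5\le\zeta\le1$, the left-hand side of~\eqref{eqn:strand weight} is at most
\begin{equation}
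\frac54\sum_{i\ne j}\rho(i,j)\,(T^{\ell-1}\zeta)(i,j)\le\frac{15}8(0.99)^{\ell-1}.
\end{equation}
Hence, the disagreement bonds satisfy~\eqref{eqn:one arm}, and their clusters are finite.
Lemma~\ref{lem:disagreement} gives $\mu=\mu'$.
Together with a union bound over $A$, it also gives~\eqref{eqn:decay}, with distances below $5\ell$ absorbed into $C_d$.
\end{proof}

\subsection{The disordered phase}

In the disordered phase, we apply the percolation criterion to a single sample.

\begin{proposition}
\label{prop:disordered}
If an ergodic Gibbs measure $\mu$ has disordered magnetization, then $\mu=\mu^0$, and $\phi^0$ satisfies~\eqref{eqn:one arm}.
Moreover, whenever $\phi^0$ satisfies~\eqref{eqn:one arm}, $\mu^0$ satisfies~\eqref{eqn:decay}.
\end{proposition}

\begin{proof}
We apply Proposition~\ref{prop:criterion} to the Edwards--Sokal bonds of $\mu$, with $\rho(i):=\Gamma p_i$ and $W(i,j):=b\one_{i=j}$.
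The first assumption is Theorem~\ref{thm:product}, and the second follows from $1-e^{-\beta}\le\beta$.
By~\eqref{eqn:disordered}, the left-hand side of~\eqref{eqn:strand weight} is
\begin{equation}
\sum_i\Gamma p_i\,(b\Gamma p_i)^{\ell-1}\le\big(b\Gamma^2\max_ip_i\big)^{\ell-1}\le(0.99)^{\ell-1}.
\end{equation}
Thus, these bonds satisfy~\eqref{eqn:one arm}, and their clusters are finite.

For a finite set $\Lambda$, let $\mathcal S$ be the set of vertices of $\Lambda$ that are not connected to $\Lambda^c$.
The event $\{\mathcal S=S\}$ does not depend on the edges inside $S$, and it forces the edges leaving $S$ to be closed.
The probability $e^{-\beta\sigma_x\cdot\sigma_y}$ that an edge is closed cancels its Boltzmann factor.
Hence, given $\{\mathcal S=S\}$ and the spins outside $S$, the spins in $S$ have law $\mu^0_S$.
As $\Lambda\uparrow\Z^d$, we have $\mathcal S\uparrow\Z^d$ almost surely.
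By (R3), $\mu=\mu^0$, and the bonds have law $\phi^0$.

For the last claim, we may assume that $r:=\dist(A,B)\ge10\ell$.
Define $\mathcal S$ as above under $\mu^0$, with $\Lambda:=\{x\mid\dist(x,A)<r\}$.
By~\eqref{eqn:one arm}, $\mathcal S$ contains every vertex within distance $r/2$ of $A$, except with probability at most $|A|(r+1)^de^{-r/2000}$.
When it does, \eqref{eqn:free comparison} gives $|\mu^0_{\mathcal S}(f)-\mu^0(f)|\le2|A|e^{-r/2000}$.
Since $g$ depends only on spins outside $\mathcal S$,
\begin{equation}
|\Cov_{\mu^0}(f,g)|\le4|A|(r+1)^de^{-r/2000},
\end{equation}
which implies~\eqref{eqn:decay}.
\end{proof}

\subsection{Proof of the main results}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Propositions~\ref{prop:dichotomy}, \ref{prop:ordered} and~\ref{prop:disordered}, every ergodic Gibbs measure is either $\mu^0$ or, for some $i$, the unique one with $i$-ordered magnetization.
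In both cases, it satisfies~\eqref{eqn:decay}.
Any Gibbs measure satisfying~\eqref{eqn:decay} is extremal: taking for $B$ the complement of a large box shows that tail events are independent of all local events.

We first identify the ordered measures.
Suppose that $\mu^i(\sigma_0=e_i)>1/q$.
Then, $\mu^i$ is ergodic and differs from $\mu^0$, whose magnetization is uniform.
Its magnetization is therefore $j$-ordered for some $j$.
As $\mu^i$ is symmetric in the colors other than $i$, we must have $j=i$, and $\mu^i(\sigma_0=e_i)>1/2$.
This applies to all $\beta>\beta_c$.
By (R3) and (R5), $\mu^i(\sigma_0=e_i)\ge1/2>1/q$ at $\beta_c$, so it applies there as well.
Thus, for all $\beta\ge\beta_c$, the ergodic Gibbs measures with ordered magnetization are exactly $\mu^1,\dots,\mu^q$, and they are distinct.

Next, we consider $\mu^0$.
For $\beta>\beta_c$, no ergodic Gibbs measure has disordered magnetization, by (R4) and Proposition~\ref{prop:disordered}.
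For $\beta<\beta_c$, the unique Gibbs measure is ergodic, and its magnetization is uniform.
This vector is not $i$-ordered for any $i$, so it is disordered, and $\phi^0$ satisfies~\eqref{eqn:one arm}.
That bound concerns increasing local events and does not depend on $\beta$, so it persists at $\beta_c$ by (R5).
By Proposition~\ref{prop:disordered}, $\mu^0$ satisfies~\eqref{eqn:decay} and is extremal for all $\beta\le\beta_c$.

Finally, let $\beta\ge\beta_c$, and let $\nu$ be a periodic Gibbs measure.
The average of its finitely many translates is an invariant Gibbs measure.
By the ergodic decomposition, this average is a convex combination of the measures listed in the theorem.
These are extremal, so the uniqueness of the extremal decomposition shows that each translate of $\nu$, and in particular $\nu$ itself, is a convex combination of them.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:FK}]
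If $\beta\ne\beta_c$, then $\mu^0$ is a convex combination of $\mu^1,\dots,\mu^q$, by (R4) and Theorem~\ref{thm:main}.
Passing to the Edwards--Sokal bonds gives $\phi^0=\phi^1$.
At $\beta_c$, we have shown that $\phi^0$ has no infinite cluster, whereas $\phi^1(0\leftrightarrow\infty)>0$.
The statement on the pressure follows from (R5).
\end{proof}

\section{On the conditions on $d$ and $q$}
\label{sec:condition}

The assumption $d\ge d_0$ enters only in Section~\ref{sec:thin}, where it separates two length scales.
A strand must be long enough for the gain $(0.99)^\ell$ to pay for the choice of its location, which requires $\ell\gg d\log d$.
It must also be short enough that its vertices interact weakly through the Green function, whatever its shape.
The choice $\ell=d^2$ meets both requirements in high dimension.
We have not tried to estimate $d_0$, and our argument would give a very large value.

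The threshold can be taken independent of $q$ and $\beta$ because of the form of the loss $\Gamma=e^{\delta(b+L)}$.
This loss is unbounded, but when $b+L$ is large, the relevant mean-field growth rate is exponentially small in $b+L$.
The tightest case is $q=3$ at the transition, where the bound of Lemma~\ref{lem:rates} is just below $0.986$.
At the same point, the disagreement bonds of the disordered phase have mean-field growth rate $2b_q(q-1)/q^2\approx1.23$.
This is why we treated that phase with Edwards--Sokal bonds.

Two parts of the conjectured picture are not covered.
The first is the range $3\le d<d_0$, where our product bound loses too much per site.
The second is the random-cluster model with non-integer $q>2$, which lacks the spin representation behind Lemma~\ref{lem:FSS}.

\end{document}
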